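\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\F}{\mathbb F}

\title{Exact values of complexity for an infinite family of closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact (Matveev) complexity of an infinite family of closed hyperbolic 3-manifolds of unbounded volume. The manifolds are integral surgeries on alternating chain links. Their complexity is the number of link components plus the sum of the absolute values of the surgery coefficients.
\end{abstract}

\maketitle

\section{Preliminaries}

A \emph{spine} of a closed $3$-manifold $M$ is a subpolyhedron whose complement is an open ball. The \emph{complexity} $c(M)$ is the least number of true vertices of an almost simple spine \cite{Mat}. For hyperbolic $M$ it equals the least number of tetrahedra from which $M$ can be glued. A minimal triangulation of such a manifold has one vertex, and none of its faces has two sides glued to form a cone \cite{JR,Bur}.

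The difficulty in computing complexity lies in the lower bounds. Among hyperbolic manifolds with cusps or geodesic boundary, exact values are known for several infinite families \cite{Ani,FMP,FV,JRST2}. Closed families with known complexity have been found among lens spaces and other Seifert manifolds \cite{JRT1,JRT2,JRST1,HS}. For closed hyperbolic manifolds the known values come from finite censuses \cite{MP}, and the lack of an infinite family is pointed out in \cite[\S1.3]{JRST2}. The closest result is due to Jaco, Rubinstein, Spreer and Tillmann \cite{JRST3}. They determine the complexity of infinitely many Dehn fillings of a fixed manifold up to an additive constant.

In this paper we give such a family. Let $k=2p$, where $p$ is a sufficiently large prime. Let $M(m)$ be the result of surgery on the alternating chain link with $k$ components, with coefficients $-m_1,m_2,\ldots,-m_{k-1},m_k$. We prove that
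$$c(M(m))=k+m_1+\cdots+m_k$$
for all sufficiently large even $m_1,\ldots,m_k$. The threshold for the $m_j$ depends on $k$. It comes from a compactness argument, and we do not compute it.

Fominykh and Vesnin \cite{FV} exclude a smaller spine by calculating an invariant from it. We do the same with a twisted Browder--Livesay signature \cite{BL,HJ}, which is the signature of a quadratic form with at most one term for each tetrahedron. The division of edges into even and odd ones comes from \cite{JRT1,JRT2}. Our isotropic vectors are algebraic versions of the compression discs used in \cite{JRST1}.

Sections 2 and 3 introduce the manifolds and the form. Section 4 shows that a smaller triangulation would contain a long layered chain around each surgery core. Section 5 shows that each of these chains costs one additional tetrahedron, which gives the formula up to a bounded error. Sections 6 and 7 remove the error.

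\section{Surgeries on chain links}

Let $p$ be an odd prime and $k=2p$. Indices are taken mod $k$, and $\epsilon_j=(-1)^j$ is called the \emph{sign} of $j$. Let $X$ be the exterior of the alternating closed chain with $k$ components and $2k$ crossings. It is hyperbolic \cite{Men}. Its group has meridians $a_j,b_j$ as generators, and relations
$$a_ja_{j+1}=a_{j+1}b_j,\qquad b_ja_{j+1}=b_{j+1}b_j .$$
The longitude commuting with $a_j$ is $\lambda_j=a_{j+1}b_{j-1}$. The manifold $M=M(m)$ is the Dehn filling which kills the elements $a_j^{\epsilon_jm_j}\lambda_j$. We always take the $m_j$ even, at least $6$, and so large that $M$ is hyperbolic \cite{Th}. Clearly $H_1(M;\mathbb Q)=0$.

Define characters $\varphi,\psi\colon\pi_1M\to\{\pm1\}$ by $\varphi(a_j)=-1$ and $\psi(a_j)=\epsilon_j$. A \emph{cocycle twisted by} a character $\eta$ is a function with $w(gh)=w(g)+\eta(g)w(h)$. The relations give the following.

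(a) Let $\eta=\varphi$, over a field of characteristic $\ne2$. The cocycles on $X$ are given by $w(a_j)=c+jd$, $w(b_j)=c+(j+2)d$ with $kd=0$. All of them extend to $M$. They are the Fox \emph{colourings}, and $w(g)$ is called the \emph{colour} of $g$ when $\varphi(g)=-1$. Thus every rational colouring is constant, while a nonconstant colouring over $\F_p$ exists. We fix one.

(b) Let $\eta$ be $\psi$ or $\varphi\psi$, over $\mathbb R$. The cocycles on $X$ have parameters $t$ and $\alpha_j$:
$$w(a_j)=-w(b_j)=t\ \text{ if }\eta(a_j)=1,\qquad w(a_j)=w(b_j)+2t=\alpha_j\ \text{ if }\eta(a_j)=-1 .$$
In the first case $w(\lambda_j)=\alpha_{j+1}-\alpha_{j-1}+2t$, and in the second $w(\lambda_j)=0$. Summing the filling relations forces $t=0$, and it follows that $H^1(M;\mathbb R_\eta)=0$. Let $w_\eta$ be the cocycle with $t=1$, $\alpha=0$. For each $j$ let $r_j$ be the cocycle, twisted by the $\eta$ with $\eta(a_j)=-1$, in which $\alpha_j=1$ and all other parameters vanish.

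A \emph{chain} of length $l$ is a sequence of tetrahedra with vertices $(1,u,g_s,ug_s)$, $s=1,\ldots,l$, where $g_s=u^sg_0$. In the $s$th tetrahedron the two opposite edges $g_s$ are identified. Its other edges are $g_{s-1}$, $g_{s+1}$ and the \emph{hinges} $u$ and $u'=g_0^{-1}ug_0$. Its two faces containing $g_{s+1}$ form an annulus bounded by the hinges, and the next tetrahedron is glued to this annulus. A chain fills a solid torus whose \emph{core} is parallel to the hinges. The orientation of $(1,u,g_s,ug_s)$ does not depend on $s$, and is the \emph{handedness} of the chain.

Now take a bipyramid with poles $N,S$ and equator $P_1\ldots P_k$, cut into $k$ tetrahedra around $NS$. Glue a tetrahedron with a new vertex $R_j$ to the face $SP_jP_{j+1}$ if $\epsilon_j=1$, and to $NP_jP_{j+1}$ otherwise. Mark the vertices of this ball by the group elements
$$N=1,\qquad P_j=b_j,\qquad R_j=b_ja_{j+1},\qquad S=b_ja_j^{-1};$$
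the last element does not depend on $j$. An edge from $g$ to $h$ gets the name $g^{-1}h$. The boundary of the ball is tiled by the quadrilaterals $SP_jR_jP_{j+1}$ and $NP_jR_jP_{j+1}$, each with one diagonal.

For each $j$ take the chain of length $m_j-1$ with $u=a_j^{\epsilon_j}$ and $g_0=a_{j+1}$, so that $g_{m_j}=b_{j-1}^{-1}$. Glue its first annulus to $SP_jR_jP_{j+1}$ and its last one to $NP_{j-1}R_{j-1}P_j$, matching the names of edges. The result $T(m)$ has one vertex and $k+\sum m_j$ tetrahedra. It has at least $k+1+\sum m_j$ edges, namely $NS$, the $a_j$, the $b_j$ and the $g_s$ with $0<s<m_j$. By the Euler characteristic its vertex link is a sphere. Its faces give the above presentation of $\pi_1M$, so $T(m)$ triangulates $M$ by geometrization and Mostow rigidity.

The face $(1,u,ug_0)$ of the $j$th chain is glued to $(S,P_j,R_j)$ if $\epsilon_j=1$ and to $(P_j,S,P_{j+1})$ otherwise. Hence the handedness of the chains alternates.

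\section{A quadratic form}

Let $T$ be a one-vertex triangulation of $M$ with $n$ tetrahedra. An edge $e$ is \emph{even} if $\varphi(e)=1$ and \emph{odd} otherwise. Its \emph{sign} is $\psi(e)$. A simplex is even if all its edges are even. The even edges of a tetrahedron are two opposite edges, or the sides of one face, or all six. In the first case we call the tetrahedron a \emph{quad}.

Declare two edges equivalent if they lie in a common even face. The classes of the generated equivalence relation on even edges are \emph{clusters}. An even edge lying in no even face is \emph{isolated}. Let $\Gamma$ be the connected graph whose \emph{nodes} are the clusters and whose \emph{arcs} are the quads, each quad joining the clusters of its two even edges.

Let $W$ be the space of real $\psi$-twisted cocycles on the complex of even simplices, and let $v=\dim W$. It is a direct sum of spaces of dimensions $g_K$, one for each cluster $K$. It contains the coboundary $\xi=1-\psi$. Regard $x\in W$ as an equivariant cochain on the universal cover, and put
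$$Q(x)=2\sum x(P_0P_1)\,x(P_2P_3).$$
The sum is over the quads, and $(P_0,P_1,P_2,P_3)$ is a positively oriented lift with $P_0P_1$ and $P_2P_3$ even. Let $\sigma$ be the signature of $Q$ and $\nu$ its negative index.

A chain with odd hinges gives a path in $\Gamma$ with a loop at each node. After changing signs of coordinates, its terms in $Q$ are $\pm(2\sum x_s^2-2\sum x_sx_{s+2})$. The sign in front is the product of the handedness and $\psi(u)$. It is therefore the same for all $k$ chains of $T(m)$, and we orient $M$ to make it positive.

\begin{lemma}\label{form}
The radical of $Q$ is spanned by $\xi$, so $\sigma=v-1-2\nu$. The number $\sigma$ does not depend on $T$, and $2\sigma\geqslant\sum m_j-4$. Every closed surface $S$ dual to $\varphi$ satisfies $\sigma\leqslant-\chi(S)+2b_0(S)$.
\end{lemma}

\begin{proof}
Let $\widetilde M$ be the double cover defined by $\varphi$, with involution $\iota$. The preimage $F$ of $S$ divides $\widetilde M$ into two halves $N$ and $\iota N$. The image $L$ of $H^1(N;\mathbb R_\psi)$ in $H^1(F;\mathbb R_\psi)$ is Lagrangian, and it carries the symmetric form $\langle x\cup\iota^*y,[F]\rangle$.

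With untwisted coefficients, the signature of this form is the Browder--Livesay invariant of the free involution. It does not depend on $S$ \cite{BL,HJ}. The twisted signature is the difference of these invariants for the double cover of $M$ defined by $\psi$ and for $M$. So it does not depend on $S$ either, and it is at most $\dim L\leqslant-\chi(S)+2b_0(S)$.

Take for $S$ the normal surface which meets each odd edge once and misses the even edges. Then $N$ retracts to the even complex. Only the quadrilaterals of $F$ contribute to the cup product, and the form is $Q$. A class in its radical extends over $\widetilde M$. It is thus zero, since $H^1(\widetilde M;\mathbb R_\psi)=0$ by (b).

For $T(m)$ the graph $\Gamma$ is a cycle of $\sum m_j/2$ nodes, each with a loop, together with the node $NS$. On the hyperplane $x(NS)=0$ the form is a sum of squares $(x_s\pm x_{s'})^2$. Hence $\nu\leqslant1$ and $\sigma\geqslant\sum m_j/2-2$.
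\end{proof}

So an \emph{isotropic} subspace, that is, one on which $Q$ vanishes, has dimension at most $\nu$, or at most $\nu+1$ if it contains $\xi$. In view of Lemma~\ref{form}, our task is to show that a minimal triangulation cannot satisfy
\begin{equation}\label{small}
n\leqslant2\sigma+k+3 .
\end{equation}

Let $s_K$ be the number of tetrahedra, other than quads, whose even edges lie in the cluster $K$. Call a nonisolated cluster \emph{thick} if each of its even faces lies in an even tetrahedron.

\begin{lemma}\label{cluster}
Suppose that no even face is a cone. Then $s_K\geqslant2g_K-2$. If $W$ vanishes on an edge of $K$ which belongs to a quad, then $s_K\geqslant2g_K$. If $K$ is thick, then $s_K\geqslant2g_K-1$, and $s_K-2g_K\to\infty$ as $s_K\to\infty$. The bounds for thick $K$ also hold with $g_K$ replaced by the dimension of the untwisted rational cocycles on $K$.
\end{lemma}

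\begin{proof}
Build $K$ from pieces of two kinds: even faces lying in no even tetrahedron, and maximal unions of even tetrahedra glued along faces. Start from one edge, and attach each piece along a boundary edge. Let $d$ be the dimension of the space of cocycles on the piece which vanish on that edge. A single face has $d\leqslant1$ and contributes $2$ to $s_K$. A union of $t$ tetrahedra with $b$ boundary faces contributes $b+t$. It is enough to show that $b+t-2d\geqslant\max(1,t-2)$.

Any two odd edges are connected by a sequence of faces, since otherwise there would be a nonconstant rational colouring. Hence the complement of the piece is connected in the dual graph of $T$. Each component of the boundary surface of the piece bounds in $M$, so there is only one component.

A cocycle on the piece which vanishes on this surface extends by zero to $M$, and is therefore zero. The surface has $3b/2$ edges, and its faces impose at least $b-1$ independent relations. Thus $d\leqslant b/2+1$, which settles the case $t\geqslant3$.

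Now let $t\leqslant2$. If $b=6$, then $d\leqslant t+1=b/2$. If $b\leqslant4$, the chosen edge does not separate the surface, because one side would be a cone. So $b-1$ relations remain independent when that edge is set to zero, and again $d\leqslant b/2$.
\end{proof}

Write $\beta(H)$ for the first Betti number of a subgraph $H\subset\Gamma$. Let $\tau(H)$ be the least number of even edges such that $H$ becomes bipartite when all quads containing them are removed. For a set $D$ of isolated edges, let $\Gamma_D$ be the graph $\Gamma$ with these nodes deleted.

Consider the vectors of $W$ which vanish on $D$ and on the $\tau(\Gamma_D)$ chosen edges. They form the direct sum of two isotropic subspaces $U_0,U_1$, supported on the two sides of the bipartition. Since $n+1=v+\beta(\Gamma)+\sum(s_K+1-g_K)$, we get
\begin{multline}\label{two}
\dim U_0+\dim U_1\geqslant 2v-n-1+\sum_K(s_K+1-g_K)\\
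+\bigl(\beta(\Gamma)-\beta(\Gamma_D)-|D|\bigr)+\bigl(\beta(\Gamma_D)-\tau(\Gamma_D)\bigr).
\end{multline}

\begin{lemma}\label{cactus}
Suppose that $\beta(\Gamma_D)-\tau(\Gamma_D)\leqslant C$, and that the nodes of a subgraph $H\subset\Gamma_D$ contain at most $C$ nonisolated edges. Then we can remove from $H$ a number of arcs bounded in terms of $C$, so that the remaining cycles are odd, pairwise disjoint, and pass only through isolated edges. Here loops count as cycles.
\end{lemma}

\begin{proof}
Adding an arc increases $\tau$ by no more than it increases $\beta$. So $0\leqslant\beta-\tau\leqslant C$ for every subgraph of $\Gamma_D$. Delete the nonisolated clusters from $H$. Then keep deleting nodes whose removal lowers $\beta$ by at least $2$. The bound on $\beta-\tau$ shows that the total decrease of $\beta$ is bounded, and the same cycles can be destroyed by removing that many arcs. The remaining cycles are disjoint, and at most $C$ of them are even.
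\end{proof}

Finally, assign to a quad $\Delta=(P_0,P_1,P_2,P_3)$ as above the formal combination of unoriented odd edges
$$\partial\Delta=P_0P_2-P_0P_3-P_1P_2+P_1P_3 .$$
The sum of $\partial\Delta$ around an isolated edge telescopes to zero. Modulo $2$ the same is true around any cluster. Hence $\sum\partial\Delta\equiv0\pmod 2$ over the arcs of any cut of $\Gamma$.

\section{Long chains}

\begin{prop}\label{chains}
Fix $k$. Suppose that for a sequence of $m$ with $\min m_j\to\infty$ the manifold $M(m)$ has a minimal triangulation satisfying \eqref{small}. Then one of these triangulations contains chains $C_1,\ldots,C_k$ with odd hinges, of length at least $11$ and without common tetrahedra, with the following properties. Each $C_j$ has the handedness of the $j$th chain of $T(m)$. There is a degree one map from the exterior of their cores to $X$ which is a homeomorphism on the boundary, extends to a map of $M$ homotopic to the identity, and takes the hinge slope of $C_j$ to the meridian $a_j$.
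\end{prop}

\begin{proof}
In this proof bounds may depend on $k$, and we pass to subsequences freely.

\emph{Step 1: the triangulation is a bounded part together with layered strings.} By \eqref{small} and \eqref{two} with $D=\emptyset$,
$$2\nu+\sum(s_K+1-g_K)+\beta(\Gamma)-\tau(\Gamma)\leqslant k+3 .$$
So $\nu$ and $\sum s_K$ are bounded, and Lemma~\ref{cactus} applies to $\Gamma$. Pairwise nonadjacent isolated edges without loops span an isotropic subspace, and a graph with disjoint cycles is $3$-colourable. Hence all but boundedly many nodes are \emph{regular}, that is, isolated edges with exactly one loop. Moreover, $\Gamma$ without its loops has bounded Betti number.

The loop at a regular node $e$ is a chain of length one. Its two occurrences divide the circle of tetrahedra around $e$ into two \emph{lobes}. Drill out the cores of all $q$ such chains, so that each $e$ is replaced by one copy for each lobe. The resulting manifold has $\dim H^1(\,\cdot\,;\F_2)\geqslant q$. A cocycle which vanishes on all even edges is constant on the odd edges. The value of a cocycle on a lobe equals the sum of its values on the opposite edges of the tetrahedra in that lobe. Therefore the matrix $I+A$ over $\F_2$, where $A$ is the adjacency matrix of the $2q$ lobes, has rank at most $q+O(1)$.

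After removing boundedly many arcs, the lobes form a forest of at least $q+q'$ trees, where $q'$ is the number of components of the regular part of $\Gamma$. Every tree has rank at least $1$. A tree with $l\geqslant3$ nodes has rank at least $\max(2,l/2)$, as one sees from an independent set. So $q'$ and the total size of these larger trees are bounded.

It follows that $T$ consists of a bounded part and boundedly many strings of regular nodes in which every lobe contains one tetrahedron. In such a string each tetrahedron is layered on an annulus formed by two faces of the previous one. Either the two hinges are distinct and the string is a chain, or the annuli are tori and the string is a layered $T^2\times I$. We may assume that the bounded part is fixed and that the lengths of the strings tend to infinity.

A torus containing an odd loop does not lie in a ball, so it bounds a solid torus. Remove the outermost solid tori which have a toral string as a collar, and drill out the remaining strings. We obtain a fixed manifold $Z$, and $M$ is obtained from it by attaching solid tori with odd cores.

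\emph{Step 2: efficiency.} The normal surface $S$ from Lemma~\ref{form} has $-\chi(S)=v+O(1)=\sigma+O(1)$. So it cannot be improved by more than $O(1)$.

The slopes on a torus in a given class mod $2$ form a tree, two slopes being adjacent if they meet twice. By \cite{BW}, in a solid torus with meridian $s$ the least $-\chi$ of a surface with boundary slope $e$ is $d(e,s)-1$. Write $d(s)$ for the distance to $s$ from a fixed slope. Suppose that a fixed torus in $Z$ bounds a solid torus $V$ containing a string, with meridian $s$. Then
\begin{equation}\label{eff}
-\chi(S\cap V)=d(s)+O(1).
\end{equation}
In particular $d(s)\to\infty$, so we may assume that the meridians are pairwise distinct along the sequence. The even edges of a toral string form a path in the tree without backtracking. By \eqref{eff}, up to a bounded error this path follows the geodesic towards the meridian.

\emph{Step 3: the JSJ decomposition of $Z$.} The manifold $Z$ is irreducible, because no core lies in a ball. If a JSJ torus bounds no solid torus in $M$, then it bounds a knot exterior in $Z$ which lies in a ball of $M$. Replace this exterior by a solid torus whose meridian is the longitude of the knot. This changes $Z$ by a degree one map, does not change $M$, and changes $\chi(S)$ by $O(1)$. It lowers the simplicial volume of $Z$, or keeps it and lowers the number of JSJ tori. Simplicial volumes are well ordered \cite{Th,So}. So we may assume that every JSJ torus bounds a solid torus, with varying meridian.

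Now $M$ is a filling of the outermost JSJ piece along slopes which all tend to infinity. This piece must be hyperbolic. By the Dehn filling theorem and Mostow rigidity it is $X$, with the given filling. On its $j$th torus the meridians converge to the slope $a_j$ and meet it once.

Consider the piece, if there is one, attached to this torus. It becomes a solid torus under infinitely many fillings in which all slopes vary. So it is Seifert fibred, and at most one fibre of the solid torus is singular. We claim that the outer meridians $s$ converge to the fibre slope.

If the multiplicity of the singular fibre is bounded, this is clear. Otherwise use coordinates in which the fibre is $\infty$. One inner meridian is some $s'$, the others are integers $l_i$, and $s=s'+\sum l_i$. By \eqref{eff} we have $d(l_i)\to\infty$ and $d(s)=d(s')+\sum d(l_i)+O(1)$. If $s$ stayed bounded, we would have $d(s')\geqslant d(s)-O(1)$, which is a contradiction. The claim follows.

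Thus the fibre is $a_j$ and there is no singular fibre. The inner solid tori are parallel to the outer one, and their meridians again converge to $a_j$ and meet it once.

Continuing inwards, we reach a solid torus attached to $Z$ with the same properties. If it is a chain, its hinge is the limit slope $a_j$. If it has a toral string as a collar, then by Step 2 the string contains a long chain with hinge $a_j$. In both cases call this chain $C_j$. Since $\nu$ is bounded, the terms of $C_j$ in $Q$ are positive, and this determines its handedness.
\end{proof}

\section{Four isotropic subspaces}

From now on $T$ is a minimal triangulation satisfying \eqref{small}, with chains as in Proposition~\ref{chains}. The word \emph{bounded} now means bounded independently of $k$ and $m$.

In the middle of $C_j$ choose a tetrahedron $\Delta_j$ whose two identified edges are odd. Let $e_j^-,e_j^+$ be its even edges and $u_j,u_j'$ its hinges. Remove the $\Delta_j$ and double their identified edges. Up to homotopy we get the exterior of the cores. So every cocycle on $X$ has values on the edges, and the $r_j$ and $w_\eta$ restrict to elements of $W$. Here we use that $\psi=\varphi\psi$ on even loops.

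Every edge $e$ also has a class in $H_1(X)$. Its reduction $[e]\in\F_2^k$ is the \emph{label} of $e$. Let $\mu_j$ be the basis of meridians, and write $\lambda_j=\mu_{j-1}+\mu_{j+1}$. Then $[u_j]=\mu_j$ and $[e_j^-]+[e_j^+]=\lambda_j$. The $j$th coordinate of $[e]$ is $r_j(e)$ mod $2$. The only relations among the $\lambda_j$ are that the sum over each sign is zero.

To an oriented face whose consecutive sides have integral classes $y,z$, assign $y\wedge z$. The total over the boundary of a tetrahedron other than $\Delta_j$ is zero. An annulus of $\Delta_j$ gives $\pm2u_j\wedge e_j^\pm$. For a set $I$ of indices put $\omega_I=\sum_{l\in I}\mu_l\wedge\lambda_l$. This is the sum of the $\mu_l\wedge\mu_{l+1}$ for which exactly one of $l,l+1$ lies in $I$.

Call $j$ \emph{open} if $u_j\ne u_j'$ as edges, and \emph{closed} otherwise. Let $k_0$ be the number of open indices. For open $j$ we have $\partial\Delta_j\equiv u_j+u_j'$ mod $2$, and these elements are independent.

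For closed $j$ the annuli of $\Delta_j$ are tori. They bound in $M$, so $\Delta_j$ is a bridge of $\Gamma$. If $I^\pm$ is the set of other indices on each side, then $\mu_j\wedge[e_j^\pm]=\omega_{I^\pm}$. So one of the two sets is empty. We call that side \emph{inner}. The edge $e_j^\pm$ has label $0$ on the inner side and $\lambda_j$ on the outer side.

Call an even edge \emph{null} if our colouring over $\F_p$ vanishes on it. Equivalently, the two odd edges of each face containing it have the same colour. For closed $j$ both $e_j^\pm$ are null.

Perform a $2$--$3$ move at every even face which lies in no even tetrahedron. Let $f$ be the number of moves. We get a triangulation $T^*$, and mark its data with a star. All its nonisolated clusters are thick. The $f$ new edges span an isotropic subspace $U_3\subset W^*$. Pairing with a new edge gives the cocycle relation of the removed face. Hence $U_3^\perp/U_3=W$ and $\nu^*=\nu+f$. Inequality \eqref{small} becomes
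\begin{equation}\label{smallstar}
4\nu^*\leqslant2v^*-n^*+k+1+f .
\end{equation}
The rest of this section takes place in $T^*$.

Call a set $J$ of closed indices \emph{admissible} if it omits an index of each sign. Then the $\lambda_j$, $j\in J$, are independent. For $j\in J$ let $\Lambda_j$ be the span of those $\lambda_i$ with $i\in J$, $i<j$ and $\epsilon_i=\epsilon_j$.

Consider the odd edges having the colour of $u_j$. Those with label in $\mu_j+\Lambda_j$ form the \emph{first class}, and those with label in $\mu_j+\lambda_j+\Lambda_j$ form the \emph{second class}. Let $F_j$ be the mod $2$ indicator function of the second class. A \emph{$j$-face} is a face with one edge of each class. The outer annulus of $\Delta_j$ consists of two $j$-faces, and no other $\Delta_i$ has a $j$-face.

\begin{lemma}\label{exit}
Starting from that annulus and passing from tetrahedron to tetrahedron through $j$-faces, one can reach a $j$-face whose even edge $d_j$ is nonisolated or belongs to a quad $\Delta$ with $F_j(\partial\Delta)=1$.
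\end{lemma}

\begin{proof}
The even edge of a $j$-face is null and has label in $\lambda_j+\Lambda_j$. So any face containing it and an edge of the second class is a $j$-face. If the lemma fails, all tetrahedra reached are quads with odd edges only of the two classes. The boundary of their union consists of the outer torus of $\Delta_j$ and of faces whose two odd edges are in the same class.

Take $\theta,\theta'\in H^1(X;\F_2)$ which vanish on $\Lambda_j$ and are dual to $\mu_j$, $\mu_j+\lambda_j$. On each of the latter faces one of $\theta,\theta'$ vanishes identically. On the torus $\theta\cup\theta'$ equals $1$. So $\theta\cup\theta'$ is nonzero on a boundary, which is impossible.
\end{proof}

Fix such edges $d_j$ for $j\in J$. They are null, have sign $+1$, and have independent labels. Let $c_K$ be the number of them in a thick cluster $K$, and put $c_K=0$ for isolated edges. The cocycles $r_i$ show that these $c_K$ edges are independent as functionals on $W^*$. Hence $c_K\leqslant g_K$, and by Lemma~\ref{cluster}
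$$\delta_K=s_K+1-g_K-c_K\geqslant0 .$$
Moreover, a bound on $\delta_K$ bounds $s_K$. A thick cluster with $\delta_K=0$ is called \emph{tight}. It has $c_K=g_K$ and $s_K=2c_K-1$. So the edges $d_j$ in it determine all twisted cocycles on it, and all untwisted rational ones. Its size is bounded, so for large $p$ they also determine the cocycles over $\F_p$. Thus \emph{all edges of a tight cluster are null and have sign $+1$.}

\begin{prop}\label{four}
There are a set $D$, consisting of the $e_j^-$ with $j$ open and some of the $d_j$, and an isotropic subspace $U_2$ spanned by some of the $d_j$, with the following property. Let $U_0,U_1$ be as in \eqref{two}, let $l$ be the number of closed indices outside $J$, and put $\delta=\beta(\Gamma^*_D)-\tau(\Gamma^*_D)+\sum\delta_K$. Then
\begin{equation}\label{main}
4\nu^*+\delta\leqslant\sum_{i=0}^3\dim U_i+2+l .
\end{equation}
\end{prop}

\begin{proof}
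Consider only those $j\in J$ for which $d_j$ is isolated. We distinguish three kinds of quads $\Delta$ containing $d_j$.
\begin{enumerate}
\item $\Delta$ has odd edges of both signs.
\item All its odd edges have sign $-\epsilon_j$, and its other even edge is some $d_i$ with $i>j$ and $\epsilon_i=\epsilon_j$.
\item All its odd edges have sign $\epsilon_j$. Moreover, either $F_j(\partial\Delta)=1$, or its other even edge is some $d_i$ with $i>j$ or $\epsilon_i\ne\epsilon_j$.
\end{enumerate}
None of these is a loop. The quad given by Lemma~\ref{exit} is of kind 1 or 3.

Choose for each $j$ at most one quad of kind 1 and at most one of kind 2 or 3. \emph{We claim that the chosen quads and the open $\Delta_j$ are distinct, and that their removal does not disconnect $\Gamma^*$.} It is enough to show that their elements $\partial\Delta$ are independent mod $2$. Suppose that a sum of some of them vanishes. Note that the four odd edges of a quad at $d_j$ form two pairs. Within each pair the colours agree and the labels differ by $[d_j]$.

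First add up the labels of the odd edges of sign $-1$. A quad of kind 1 gives $[d_j]$, and all other quads give $0$. So kind 1 does not occur in the sum.

Next suppose that kind 2 occurs, and take the largest such $j$ of a given sign. Keep only the edges of sign $-\epsilon_j$. Replace them by their labels modulo $\Lambda_j$ and modulo the $\lambda_i$ with $i\in J$, $\epsilon_i\ne\epsilon_j$. The quad of $j$ gives four distinct classes, and all other quads give $0$. So kind 2 does not occur.

Finally, take the largest $j$ of a given sign with a quad of kind 3, and keep the edges of sign $\epsilon_j$. Apply $F_j$, or pass to labels modulo $\Lambda_j$, according to the case. Only the quad of $j$ survives. So only open $\Delta_j$ remain, and these are independent. This proves the claim.

Now consider the $d_j$ without loops. For each quad joining two of them draw an arrow $j\to i$, directed so that the quad is of kind 2 or 3 for $j$. If $\epsilon_i=\epsilon_j$, the arrow goes to the larger index. If $\epsilon_i\ne\epsilon_j$, then $d_i$ has faces with odd edges of both signs, so it lies in a quad of kind 1.

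Let $P$ be the set of these indices which have both an outgoing arrow and a quad of kind 1. The arrows among the remaining indices form no directed cycle. So the remaining indices contain a set $I$, with no arrows inside it, such that each of the others has an arrow into $I$.

Let $D$ consist of the $e_j^-$ with $j$ open, the $d_j$ with loops, and the $d_j$ with $j\in P\cup I$. Let $U_2$ be spanned by the $d_j$ with $j\in I$. Choose quads as follows:
\begin{itemize}
\item for $d_j$ with a loop, and for $j\in I$, the quad from Lemma~\ref{exit};
\item for $j\in P$, a quad of kind 1 and an outgoing arrow;
\item for every other $j$, an arrow into $I$.
\end{itemize}
All of these meet $D$. By the claim, $\beta(\Gamma^*)-\beta(\Gamma^*_D)$ is at least the number of chosen quads, plus $k_0$, plus the number of loops at $D$. So every open index, and every index with $d_j$ isolated, contributes at least $1$ to the left side of
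$$\beta(\Gamma^*)-\beta(\Gamma^*_D)-|D|+\dim U_2\geqslant k_0+|J|-\sum c_K .$$
Together with \eqref{two} and \eqref{smallstar} this gives \eqref{main}.
\end{proof}

The next lemma uses the twisting of the chain link. Its last step is the familiar fact that a Fox colouring modulo a large prime needs many colours; compare \cite{NNS}.

\begin{lemma}\label{open}
For large $p$ we have $\nu\leqslant5$, and $k_0\to\infty$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Take $J$ with $l\leqslant2$. We have $\dim U_3=\nu^*-\nu$, and $\xi$ lies in at most one of $U_0,U_1,U_2$. So \eqref{main} gives $\nu+\delta\leqslant5$.

Suppose that $k_0$ is bounded. Replace the odd edges in $\partial\Delta$ by their colours. The result is $0$ if $\Delta$ has a null even edge. Otherwise call $\Delta$ \emph{active}. Its colours then form a parallelogram, and $\partial\Delta$ is either $\pm([c_1]-[c_2]+[c_3]-[c_4])$ with distinct $c_i$, or $\pm([c_1]-2[c_2]+[c_3])$ with $2c_2=c_1+c_3$.

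Apply Lemma~\ref{cactus} to $\Gamma^*_D$ with the tight clusters deleted. Let $\mathcal C_0$ be the set of colours which occur on the removed arcs, on the quads at the open $e_j^-$, and on the tetrahedra with an even face in a cluster that is not tight. Its size is bounded. Modulo these colours, $\partial\Delta$ sums to zero around every node of the remaining graph.

Hence on each bridge $\partial\Delta$ vanishes modulo $2$ and $\mathcal C_0$. So the colours of an active bridge lie in the set $\mathcal C$ of midpoints of pairs from $\mathcal C_0$. Now work modulo $\mathcal C$, with integer coefficients. Along each cycle $\partial\Delta$ alternates in sign. The cycles are odd, so it vanishes there too. Thus all colours of active quads lie in the bounded set $\mathcal C$.

Replace every colour $c$ by an unknown rational number $z_c$. Introduce one more unknown for each edge of a thick cluster which is not tight. We obtain a rational colouring provided that $\partial\Delta$ vanishes on the active quads and the face relations hold at these clusters. This is a linear system with bounded integer coefficients. It involves only the additional unknowns and the $z_c$ with $c\in\mathcal C$.

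If some colour outside $\mathcal C$ occurs, its indicator function is a nonconstant solution. Otherwise the system has boundedly many unknowns and a nonconstant solution mod $p$, hence one over $\mathbb Q$ when $p$ is large. Both cases contradict (a).
\end{proof}

\section{Branches}

We return to $T$. Normalize the coordinates along each $C_j$ as in Section 3, and call $x(e_j^-)-x(e_j^+)$ the $j$th \emph{jump} of $x\in W$. Put
$$\widehat Q(x)=Q(x)-\sum_j\bigl(x(e_j^-)-x(e_j^+)\bigr)^2 .$$
The graph $\widehat\Gamma$ of this form is $\Gamma$ without the arcs $\Delta_j$. It has $k-k_0+1$ components, namely the inner sides and one \emph{main} component.

Let $w$ be a cocycle from (b). Then
\begin{equation}\label{stokes}
Q(x,w)=0\quad\text{if $x$ vanishes on all the $e_j^\pm$.}
\end{equation}
Indeed, in the notation of Lemma~\ref{form}, the product $w\cup\iota^*x$ extends from $F$ to a cocycle on $\iota N$ which is zero on the lifts of the $\Delta_j$. The same holds in $T^*$.

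\begin{lemma}\label{hat}
The radical of $\widehat Q$ is spanned by the $r_j$ and has dimension $k-1$. The negative index of $\widehat Q$ is $\nu$.
\end{lemma}

\begin{proof}
Let $w$ be twisted by $\eta$. On each half of $C_j$ its values on even edges are constant if $\eta(u_j)=-1$. If $\eta(u_j)=1$, they form an arithmetic progression with difference $2w(u_j)$. With \eqref{stokes} this gives
$$\widehat Q(x,w)=\sum_{\eta(u_j)=1}2w(u_j)\bigl(x(e_j^-)-x(e_j^+)\bigr).$$
So the $r_j$ lie in the radical. Their span contains $\xi$, and their jumps fill a subspace of codimension $2$ in $\mathbb R^k$.

Conversely, the jumps of a radical vector satisfy the two independent relations given by $w_\psi$ and $w_{\varphi\psi}$. A radical vector without jumps is a multiple of $\xi$, by Lemma~\ref{form}. This proves the first statement.

If $\eta(u_j)=-1$, the $j$th jump of $w_\eta$ is zero. Otherwise it is the value of $w_\eta$ on the filling slope, minus $2w_\eta(u_j)$. The slope is oriented by the handedness of $C_j$, which is that of $T(m)$. Hence $w_\psi$ and $w_{\varphi\psi}$ are orthogonal, and
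$$\widehat Q(w_\eta)=2\sum_{\eta(a_j)=1}\bigl(m_j+\epsilon_jw_\eta(\lambda_j)-2\bigr)>0 .$$
Project any $x$ orthogonally away from these two vectors, and add a radical vector to cancel its jumps. We get a vector $x'$, depending linearly on $x$, with $Q(x')=\widehat Q(x')\leqslant\widehat Q(x)$. Since $\widehat Q\leqslant Q$, the two negative indices agree.
\end{proof}

A \emph{branch} is a subgraph $B\subset\widehat\Gamma$ together with a nonzero vector $y_B\in W$ supported in $B$, of one of two types. In the first, $B$ is a component of $\widehat\Gamma$ and $y_B$ lies in the radical. In the second, $B$ is cut off by a bridge whose even edge outside $B$ is $h$, and $\widehat Q(y_B,x)=x(h)$ for all $x\in W$. The following is a variant of Parter's theorem on matrices supported on trees \cite{Par}.

\begin{lemma}\label{branches}
There are at least $k_0-O(1)$ pairwise disjoint and nonadjacent branches.
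\end{lemma}

\begin{proof}
Let $l_K$ be the number of loops at $K$. Call $K$ \emph{deficient} if $l_K<g_K$. It then supports an isotropic subspace of dimension $g_K-l_K\leqslant6$. If there are $d$ deficient clusters, no seven of them are pairwise nonadjacent. By Tur\'an's theorem they are joined by at least $d^2/12-d$ arcs.

Let $d'$ be the number of other clusters which have an edge, belonging to a quad, on which $W$ vanishes. Call all these $d+d'$ clusters \emph{hubs}. Restrict $\widehat Q$ to the vectors which vanish on the hubs and lie on a fixed generic line in each other cluster. Let $\kappa$ be the codimension of this subspace, and let $\beta$ be the Betti number of $\widehat\Gamma$ without loops. From $n\leqslant2v+k+1$ we get
$$\beta\leqslant k-k_0+2+\sum_K(2g_K-s_K-l_K-1).$$
By Lemma~\ref{cluster} it follows that $\beta+\kappa\leqslant k-k_0+2-d'+7d$.

Choose a spanning forest of $\widehat\Gamma$. Let $\beta_1$ be the number of other arcs, not loops, which meet a hub. Each of the remaining $\beta-\beta_1$ arcs outside the forest gives a term $2zz'$, where $z,z'$ are multiples of coordinates. Cancel it by adding $(z-z')^2$. We get a form $Q'\geqslant\widehat Q$ supported on a forest, with nonzero coefficients on its arcs. By Lemma~\ref{hat} its nullity is at least $k_0-3+d'-7d+\beta_1$.

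Root the forest. Repeatedly remove a minimal full subtree on which $Q'$ is not positive semidefinite, and declare its root to be a hub. At least half of these subtrees are pairwise nonadjacent, so there are at most $2\nu$ of them. Once all hubs are deleted, $Q'$ is positive semidefinite on each remaining tree. If it is singular there, its kernel is spanned by a vector with no zero coordinate. So there are at least $k_0+d'-7d+\beta_1-O(1)$ singular trees.

Discard the trees joined to two or more hubs in the forest. There are at most $d+d'+2\nu$ of them. Discard also those meeting one of the $\beta_1$ arcs. At least $d^2/12-2d$ of these arcs join two hubs, so $k_0-O(1)$ trees survive.

On the span of their null vectors, $\widehat Q$ is minus the sum of the added squares, so this sum has rank at most $\nu$. Each square involves at most two trees. After discarding $2\nu$ more trees, all the squares vanish on this span. Each remaining tree is then joined to the rest of $\widehat\Gamma$ by at most one arc.

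The remaining null vectors span an isotropic space for $\widehat Q$. So the map $y\mapsto\widehat Q(y,\cdot\,)$ has rank at most $\nu$ on it. Hence at most $\nu$ of these vectors pair nontrivially with a vector of $W$ supported in their own tree. The others define branches.
\end{proof}

\begin{lemma}\label{hub}
If $p$ is large, there is a branch $B$ in the main component, cut off by a bridge $\Delta$ with outer edge $h$, with the following properties.
\begin{enumerate}
\item $[h]=0$, and $w_\eta(h)\ne0$ for some $\eta$.
\item The odd edges of $\Delta$ are the hinges of two open chains.
\item The closed indices whose outer edge $e_j^\pm$ lies in $B$ form an admissible set, and so do the other closed indices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be one of the branches of Lemma~\ref{branches} which is cut off by a bridge in the main component. Pairing $y_B$ with the $r_j$ gives $r_j(h)=0$. So $[h]=0$, and each of the two faces of the bridge at $h$ has two odd edges with equal labels.

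Call an open index \emph{unmatched} if exactly one of its edges $e_i^\pm$ lies in $B$, and write $g_i$ for the label of that edge. Summing $\partial$ over the cut around $B$, we see that the four odd edges of the bridge add up to $\sum(u_i+u_i')$ over the unmatched $i$. So there are at most two unmatched indices.

If there are two, $i$ and $j$, the faces at $h$ have sides $h,u_i,u_i'$ and $h,u_j,u_j'$. The integral class of $h$ is then a multiple of both $u_i$ and $u_j$, hence zero. If there are fewer, all four odd edges have the same label. Indeed, either the two faces share an odd edge, or one of them is a M\"obius band with core $u$. In the latter case $h=\pm2u$ in homology, and the other face is a M\"obius band or contains both hinges.

In either case the two faces at $h$ contribute a multiple of $4$ to the sum of wedge products over the boundary of the tetrahedra of $B$. Therefore
\begin{equation}\label{wedge}
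\sum_{i\text{ unmatched}}\mu_i\wedge g_i=\omega_I .
\end{equation}
Here $I$ consists of the open indices with both edges in $B$ and the closed indices with their outer edge in $B$.

Suppose that $B$ has at most one unmatched index. By \eqref{wedge}, $I$ is empty or contains all the other indices. The second possibility occurs for at most two branches. In the first, $g_i=0$ if there is an unmatched $i$. So all odd edges which $B$ shares with the rest of the triangulation have one label. The same is true for each inner side. Call these branches, and the branches lying in inner sides, \emph{small}.

Suppose there were more than $\nu$ small branches. Then a nontrivial combination of their vectors would lie in the radical of $\widehat Q$, so it would equal some $\sum\alpha_jr_j$. The only relation among the $r_j$ involves all of them. So we may assume that $\alpha_1=0$ and, after scaling, that the $\alpha_j$ are coprime integers.

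The reduction of this combination is a class $\theta\in H^1(X;\F_2)$ with $\theta(\mu_j)\equiv\alpha_j$. It vanishes on all even edges outside the small branches. Join two hinges by a sequence of faces. The value of $\theta$ on odd edges does not change across a face outside the small branches and inner sides. It also takes the same value on entering and on leaving one of these. So all the $\alpha_j$ are even, which is a contradiction.

Thus $k_0-O(1)$ branches have exactly two unmatched indices. By Lemma~\ref{open}, there is an open $i$ for which $e_i^+$ and $e_i^-$ lie in two such branches $B^\pm$. Denote their data by $g^\pm$, $I^\pm$, and let $j^\pm$ be their second unmatched indices. Since there are many further branches, some index lies outside $I^+\cup I^-\cup\{i,j^+,j^-\}$.

By \eqref{wedge}, the set $I^\pm$ is a union of arcs of the cycle of indices cut at $i$ and $j^\pm$. For $l\ne i,j^\pm$, the label $g^\pm$ contains $\mu_l$ exactly when $l=i-1$ or $l=i+1$, and $l\in I^\pm$. As $g^++g^-=\mu_{i-1}+\mu_{i+1}$, we may assume that $g^+$ contains $\mu_{i+1}$. It cannot contain $\mu_{i-1}$ as well, since then $I^+\cup\{i,j^+\}$ would be everything.

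Take $B=B^+$. Statement (2) has been proved. Statement (3) holds because $I^+$ omits $i$ and $i-1$, while $i+1$ is either open or in $I^+$.

Suppose that $e_i^+$ had sign $+1$. Then $g^+$ would contain an even number of $\mu_l$ with $\epsilon_l\ne\epsilon_i$. These would be $\mu_{i+1}$ and $\mu_{j^+}$, with $j^+\ne i\pm1$. Then $g^-$ would contain $\mu_{i-1}$ and $\mu_{j^+}$. So $j^-=j^+$, and $I^+,I^-$ would be the two complementary arcs. This has been excluded, so $e_i^+$ has sign $-1$.

Choose $\eta$ with $\eta(u_i)=1$. The edge $e_i^+$ conjugates $u_i$ to $u_i'$, so $w_\eta(u_i')=-w_\eta(u_i)=\pm1$. The edge $h$ is null-homologous and bounds a face with $u_i$ and $u_i'$. Hence $w_\eta(h)=\pm(w_\eta(u_i)-w_\eta(u_i'))=\pm2$.
\end{proof}

\section{Calculating the complexity}

\begin{theorem}
Let $p$ be a sufficiently large prime and $k=2p$. There is $m_0$ such that for all even $m_1,\ldots,m_k\geqslant m_0$ the closed manifold $M(m)$ is hyperbolic and
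$$c(M(m))=k+m_1+\cdots+m_k .$$
\end{theorem}

\begin{proof}
The triangulation $T(m)$ gives the upper bound. Suppose that the lower bound fails for a sequence of $m$ with $\min m_j\to\infty$. By Lemma~\ref{form} the minimal triangulations satisfy \eqref{small}. Take $T$ from Proposition~\ref{chains}, and $B,\Delta,h$ from Lemma~\ref{hub}.

We first obtain \eqref{main} with $l=0$. The arc $\Delta$ is still a bridge of $\Gamma^*$ without the open $\Delta_j$. Carry out the constructions of Lemma~\ref{exit} and Proposition~\ref{four} separately on its two sides, for the two admissible sets of Lemma~\ref{hub}(3). By Lemma~\ref{hub}(2) the quad $\Delta$ has no $j$-face. So each $d_j$ lies on the side of its index, and no quad joins edges $d_j$ from different sides.

The claim in the proof of Proposition~\ref{four} remains true for the union of the two families. Indeed, restrict a cut to one side. We get a cut consisting of quads chosen on that side, some open $\Delta_j$, and possibly $\Delta$. All the maps used in the proof of the claim vanish on $\partial\Delta$ and on the $\partial\Delta_j$. So the cut contains no chosen quad, and it is then empty. Thus
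\begin{equation}\label{last}
4\nu^*+\delta\leqslant\sum_{i=0}^3\dim U_i+2 .
\end{equation}

Next we restrict the forms to the hyperplane $x(h)=0$. The vector $y_B$ is isotropic for $\widehat Q$, and $\widehat Q(y_B,x)=x(h)$. This functional is nonzero by Lemma~\ref{hub}(1). So the restriction of $\widehat Q$ has negative index $\nu-1$. Since $Q\geqslant\widehat Q$, the restriction of $Q$ has negative index at most $\nu-1$. Hence the restriction of $Q^*$ has negative index at most $\nu^*-1$.

Suppose that $x\in U_i$ lies in the radical of this restriction, so that $Q^*(x,z)=c\,z(h)$ for some $c$ and all $z$. The edges $e_j^\pm$ have loops, so $x$ vanishes on them. By \eqref{stokes}, $0=Q^*(x,w_\eta)=c\,w_\eta(h)$. Hence $c=0$, and $x$ is a multiple of $\xi$.

Consequently $\dim U_i\leqslant\nu^*-1$, with $1$ added if $U_i$ does not vanish on $h$ and $1$ added if $\xi\in U_i$. The edge $h$ is an edge of $T$ with label $0$, so $U_2$ and $U_3$ vanish on it. Neither of these two spaces contains $\xi$. The spaces $U_0,U_1$ have disjoint supports. So $\sum\dim U_i\leqslant4\nu^*-3$, unless $\xi$ lies in $U_0$ or $U_1$, in which case the bound is $4\nu^*-2$.

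Comparing with \eqref{last}, we find that $\delta=0$ and $\xi\in U_0\cup U_1$. The second condition implies that no quad of $T^*$ has two even edges of sign $-1$. The first implies that all thick clusters are tight, so their edges have sign $+1$.

Give each odd edge the colour $0$ or $1$ according to its sign. Around an even edge of sign $+1$, the two colours on each face agree. Around an even edge of sign $-1$, which is isolated, all opposite edges have sign $+1$. So the difference of the two colours is the same on all its faces. We have obtained a nonconstant rational colouring of $M$. This contradicts (a), and the theorem follows.
\end{proof}

\begin{corollary}
Every sufficiently large even integer is the complexity of a closed hyperbolic $3$-manifold. There are closed hyperbolic $3$-manifolds of arbitrarily large volume for which $T(m)$ is a minimal triangulation.
\end{corollary}

\begin{proof}
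For the first statement, fix $k$ and vary $m$. For the second, recall that $\operatorname{vol}M(m)\to\operatorname{vol}X$ as $\min m_j\to\infty$ \cite{Th}. The volume of $X$ is at least $k$ times that of the regular ideal tetrahedron \cite{Ad}.
\end{proof}

\end{document}
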